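\documentclass[final]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\hb{\bar h}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\cB{\mathcal B}\def\cV{\mathcal V}
\def\sG{\mathsf G}\def\sR{\mathsf R}\def\sC{\mathsf C}
\def\bK{\mathbf K}\def\bS{\mathbf S}\def\bN{\mathbf N}\def\bD{\mathbf D}
\def\fn{\mathfrak n}
\def\be{\begin{equation}}\def\ee{\end{equation}}
\newenvironment{proof}{\par\noindent{\em Proof.} }{\hfill$\Box$\par\medskip}

\begin{document}
\title{Uniform convergence through shocks of exponential splitting methods for the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
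\maketitle

\begin{abstract}
We prove that asymptotic preserving splitting methods for the hard sphere Boltzmann equation converge uniformly in the Knudsen number, through the formation and interaction of shocks, for plane flows of small total variation. The collision step may be solved exactly, or by a convex exponential Runge-Kutta scheme followed by a relaxation of the velocity tails. The total variation and the $L^1$ distance of numerical solutions are bounded independently of the time, the time step and the Knudsen number. At zero Knudsen number we obtain the convergence of the transport-projection kinetic scheme to the entropy solution of the full Euler equations. These results follow from a general stability theorem for conservative and dissipative one-step methods.
\end{abstract}

{\bf Keywords:} Boltzmann equation, asymptotic preserving schemes, exponential integrators, operator splitting, shock waves, total variation.

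\section{Introduction}

Near the fluid regime a practical solver for the Boltzmann equation has to use time steps $\Delta t$ much larger than the Knudsen number $\eps$. Asymptotic preserving (AP) methods \cite{Jin} are designed for this purpose. They include the time relaxed schemes of \cite{GPT}, the penalization method of \cite{FJ}, and the exponential Runge-Kutta methods of Dimarco and Pareschi \cite{DP}, which rely on a splitting between transport and collisions. The analysis in \cite{DP} concerns the space homogeneous step. The accuracy of the splitting in stiff regimes is left open there, and a shock tube problem is examined only numerically. The underlying question is whether the computed solution approaches the true one as $\Delta t\to0$, uniformly in $\eps$, also when the flow contains shocks.

Uniform convergence has been proved for relaxation systems with a scalar limit \cite{FR} and for linear problems \cite{HS}. For gas dynamics even the case $\eps=0$ appears to be open. An AP splitting then reduces to free transport followed by projection on Maxwellians \cite{Pu,Pe}. Schemes of this type are known to converge after shock formation for scalar laws \cite{Br} and for isentropic gas dynamics with $\gamma=3$ \cite{Va}, where infinitely many entropies are available. For the full Euler system one has to control the total variation. Bianchini and Bressan did this for artificial viscosity \cite{BB}, and Bianchini for the semidiscrete upwind scheme \cite{Bi}. For the Boltzmann equation itself, the Euler limit to Riemann solutions is studied in \cite{CKK}, and the limit to general small BV solutions was obtained very recently in \cite{GD}. In all these results time is continuous. Such bounds need not survive discretization: they fail for the Godunov and Lax-Friedrichs schemes \cite{BBJ1,BBJ2}.

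In this paper we answer the question for plane hard sphere flows of small variation. We prove BV and $L^1$ stability with constants independent of $t$, $\eps$ and $\Delta t$ (Theorem~\ref{th:1}), and convergence uniformly in $\eps\in[0,1]$ (Theorem~\ref{th:2}). No relation between $\eps$ and $\Delta t$ is assumed, and the data need not be in local equilibrium. As in \cite{DP}, only time is discretized. We do not use the results of \cite{GD}, and we claim no priority for the fluid limit of the equation itself.

The stability theorem applies to a general class of iterations $f^{n+1}=\Phi(f^n)$ (Theorem~\ref{th:3}). In \cite{BB} it is essential that $u_t$ and $u_x$ solve the same linearized equation, so that their Jacobians measure the distance from a travelling wave. A time difference has no such property. We therefore attach to the iteration a nonlocal conservation law in continuous time, which reproduces it up to terms of Jacobian type. We then replace the center manifold decomposition of \cite{BB} by the sequence of all powers of the flux operator applied to the solution. The functionals used to estimate this sequence are adaptations of the length, area and transversal functionals of \cite{BB}; the last of these goes back to Glimm \cite{Gl}.

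Section 2 introduces the equation and the splitting. Section 3 describes the schemes and states the main results. The general stability theorem is proved in Section 4 and applied in Section 5. Some open problems are collected in Section 6.

\section{The Boltzmann equation}

We consider
\be\label{eq:B}
\partial_tf+v_1\partial_xf=\frac1\eps Q(f,f),\qquad f|_{t=0}=f_0\ge0,\qquad x\in\R,\ v\in\R^3,
\ee
with the hard sphere operator
\[
Q(f,g)=\frac1{4\pi}\int_{\R^3\times S^2}|v-v_*|\big(f(v')g(v_*')-f(v)g(v_*)\big)\,dv_*\,dn,
\]
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|n$. Distribution functions are assumed invariant under rotations about the $v_1$ axis. We write $\langle\cdot\rangle$ for the integral in $v$, $m=(1,v_1,|v|^2/2)$ and $U[f]=\langle mf\rangle$. The Maxwellian with moments $U$ is $M[U]$, and $M[f]=M[U[f]]$. The formal limit of (\ref{eq:B}) is the Euler system
\be\label{eq:E}
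\partial_tU+\partial_x\langle v_1mM[U]\rangle=0 .
\ee

Let $M_0$ be the standard Gaussian. Near $U[M_0]$, system (\ref{eq:E}) is strictly hyperbolic, its fields are genuinely nonlinear or linearly degenerate, and $\langle M[U]\log M[U]\rangle$ is a strictly convex entropy. Hence it generates a semigroup $S_t$ on a domain containing all $U$ with $U-U[M_0]\in L^1$ of small total variation. We use the uniqueness theorem of Bressan and Guerra \cite[Theorem 1.1]{BG}: {\em every $L^1$-continuous entropy weak solution with values in this domain is a trajectory of $S_t$.} For small BV data that are not integrable, $S_tU_0$ is defined on bounded sets by cutting off $U_0$ far away.

Let $\|\cdot\|$ be the norm of $H=L^2(M_0^{-1}dv)$, let $\Pi$ be the orthogonal projection on the span of $mM_0$, and put $\Pi^\perp=I-\Pi$ and $[v]=1+|v|$. For $1\le R\le\infty$ let $Q_R$ have the kernel $\min(|v-v_*|,R)$, and write
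\[
-L_Rg=Q_R(M_0,g)+Q_R(g,M_0)=-\nu_Rg+K_Rg .
\]
The index is omitted when $R=\infty$. The following facts are classical \cite{Gr,CIP,BM} and uniform in $R$. We have $\nu_R\simeq\beta:=\min([v],R)$. The operator $L_R$ is self-adjoint with $L_R\Pi=0$ and $c\Pi^\perp\le L_R\le2R$, and $L\ge c\Pi^\perp\nu\Pi^\perp$. If $w=e^{\vartheta[v]}$ with $0\le\vartheta\le1$, then $wK_Rw^{-1}$ is bounded. Moreover
\be\label{eq:bil}
\|\beta^{-1/2}wQ_R(p,q)\|\lesssim\|\beta^{1/2}wp\|\,\|wq\|+\|wp\|\,\|\beta^{1/2}wq\| .
\ee
For the gain term, (\ref{eq:bil}) follows from the Cauchy-Schwarz inequality in $(v_*,n)$, the change to post-collisional variables, and $w(v)\le w(v')w(v'_*)$. For the loss term it is immediate.

\subsection{Operator splitting and admissible collision steps}

For $\eps\ge0$ and $\Delta t>0$ set
\[
h=\Delta t/\eps\in(0,\infty],\qquad \hb=\min(h,1),\qquad \ell=\max(\eps,\Delta t).
\]
Let $\mathcal T_tf=f(x-v_1t,v)$, and let $\cC_h$ be a collision step acting at each $x$. The numerical solution $f=f^{\eps,\Delta t}$ is given by $f(0)=f_0$ and
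\be\label{eq:split}
f(t)=\mathcal T_{t-n\Delta t}\,\cC_h\big(f(n\Delta t)\big),\qquad n\Delta t<t\le(n+1)\Delta t .
\ee
With $d(v)=\min(\hb[v],1)$ and a constant $\kappa\in(0,1]$ we define
\[
\|g\|_d=\|d^{1/2}g\|,\qquad \|g\|_*=\|d^{-1/2}e^{\kappa\hb[v]}g\| .
\]

\begin{definition}
A family $\cC_h$, $0<h\le\infty$, is {\em admissible} if it is holomorphic on a fixed ball about $M_0$ in the complexification of $H$, is real on real functions, and satisfies the following, with constants independent of $h$.
\begin{itemize}
\item[\rm(C1)] It conserves $U[f]$, fixes Maxwellians, preserves nonnegativity and does not increase $\langle f\log f\rangle$.
\item[\rm(C2)] $C_h=D\cC_h(M_0)$ satisfies $\|C_h\Pi^\perp\|\le1-c\hb$.
\item[\rm(C3)] $\cC_h(M_0+g)=M_0+\theta_hg+\Gamma_h(g)$, where the function $\theta_h(v)\ge0$ and the map $\Gamma_h$ satisfy, for some $k\ge1$,
\[
1-C\hb[v]^k\le\theta_h\le e^{-2\kappa\hb[v]},\qquad
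\|\Gamma_h(g)\|_*\le C\|g\|\big(\hb^{1/2}+\|g\|_d\big).
\]
\item[\rm(C4)] For $\varphi\in C_c(\R^3)$ we have $\langle\varphi(\cC_h(f)-f)\rangle=h\langle\varphi Q(f,f)\rangle+o(h)$ as $h\to0$, uniformly on the ball.
\end{itemize}
\end{definition}

We measure the data by
\[
\delta_\ell(f_0)=\sup_x\|f_0-M_0\|+\|\partial_xf_0\|_{(\ell)},\qquad
\|g\|_{(\ell)}=\sum_{i=0}^2\ell^{\,i}\int_\R\|\partial_x^ig\|\,dx .
\]
A fixed small smooth datum has small $\delta_\ell$ for all $\ell\le1$. The same is true of any small BV datum, such as a weak shock tube, once it is mollified at the scale $\ell$.

\section{Exponential methods}

\subsection{Exponential Runge-Kutta schemes for hard spheres}

The schemes of \cite{DP} require a bounded collision frequency, so for hard spheres the kernel has to be truncated. Fix $R_0\ge1$, and choose $R=R(h)$ with $1\le R\le R_0\hb^{-1/3}$ and $R\to\infty$ as $h\to0$. Put $\mu=2R$, $\lambda=\mu h$, $P(f)=Q_R(f,f)+\mu f$ and $M=M[f]$. An explicit exponential Runge-Kutta step reads
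\begin{align*}
F_i&=M+e^{-c_i\lambda}(f-M)+\lambda\sum_{j<i}A_{ij}(\lambda)\big(P(F_j)/\mu-M\big),\\
\cE_h(f)&=M+e^{-\lambda}(f-M)+\lambda\sum_iW_i(\lambda)\big(P(F_i)/\mu-M\big).
\end{align*}
We assume consistency, $\sum_iW_i=1+O(\lambda)$, and the convexity conditions of \cite{DP}:
\[
A_{ij},W_i\ge0,\qquad\lambda\sum_jA_{ij}\le1-e^{-c_i\lambda},\qquad\lambda\sum_iW_i\le1-e^{-\lambda}.
\]
The first order integrating factor scheme is an example.

The truncation removes most collisions of very fast particles. We compensate for this by a relaxation with velocity dependent rate, as in the BGK models of \cite{St}. For a fixed $k\ge2$ let
\[
\mathcal A_h(f)=af+(1-a)\widetilde M,\qquad a(v)=\exp\big(-hR\,([v]/R)^k\big),
\]
where the three parameters of the Maxwellian $\widetilde M$ solve $\langle m(1-a)(\widetilde M-f)\rangle=0$. On bounded sets of velocities $1-a=O(hR^{1-k})$, so this step does not affect consistency. The collision step is
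\be\label{eq:scheme}
\cC_h=\mathcal A_h\circ\cE_h\quad(h<\infty),\qquad \cC_\infty(f)=M[f].
\ee

\begin{proposition}\label{pr:adm}
The step (\ref{eq:scheme}) is admissible. So is the exact flow of $\partial_tf=Q(f,f)$ over the time $h$, with $\cC_\infty(f)=M[f]$.
\end{proposition}

\begin{proof}
Write $f=M_0+g$. The case $h=\infty$ is immediate.

{\em The step $\mathcal A_h$.} The weight $(1-a)/(1-a(0))$ lies between $1$ and $[v]^k$. By the implicit function theorem, $\widetilde M$ is holomorphic on a ball independent of $h$, and $\|[v]^ke^{[v]}(\widetilde M-M_0)\|\lesssim\|g\|$. The step is conservative and positive, and it fixes Maxwellians. It is entropic by convexity, because
\[
\langle(1-a)(f\log f-\widetilde M\log\widetilde M)\rangle\ge\langle(1-a)(1+\log\widetilde M)(f-\widetilde M)\rangle=0 .
\]
Its linearization is $I-E$, where $E$ is self-adjoint with quadratic form $\min_q\|(1-a)^{1/2}(g-\Pi q)\|^2$. Hence $(1-a(0))\Pi^\perp\le E\le I$.

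{\em The step $\cE_h$.} Let $f\ge0$ have density $\varrho\le2$. Then $p=P(f)/\mu$ is nonnegative and has the moments of $f$. Let $F'$ be obtained from $f\otimes f$ by performing a collision with probability $\varrho\min(|v-v_*|,R)/\mu\le1$. This Markov operation preserves Lebesgue measure, so it does not increase entropy. Since $F'$ has the same marginals as $p\otimes p$, subadditivity of entropy gives $\langle p\log p\rangle\le\langle f\log f\rangle$ (compare \cite{Vi}). Convexity now gives (C1), as in \cite{DP}. It also shows that $D\cE_h(M_0)$ is a contraction, because $0\le I-L_R/\mu\le I$.

By (\ref{eq:bil}) the stages are bounded holomorphic functions of $g$, uniformly in $h$. For $\lambda\le1$ we have $F_i=f+O(\lambda)$. Using the Schwarz lemma for the remainder, we get
\be\label{eq:euler}
\cE_h(f)=f+hQ_R(f,f)+O(\lambda^2\|g\|),\qquad\lambda^2\lesssim h^{4/3}.
\ee
This gives (C4). It also gives (C2) for $h\le h_0$, with $h_0$ small, since $L_R\ge c\Pi^\perp$. For $h\ge h_0$, (C2) follows from $1-a(0)\ge c$.

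Finally $ae^{\kappa\hb[v]}\lesssim1$ and $1-a\le\hb[v]^k$. For $h\ge h_0$ this proves (C3) with $\theta_h=0$. For $h\le h_0$ take $\theta_h=a(1-h\nu_R)$. Then $\theta_h\le e^{-ch[v]}$, because $R([v]/R)^k+\beta\ge[v]$, and by (\ref{eq:euler})
\[
\Gamma_h(g)=a\big(hK_Rg+hQ_R(g,g)+O(h\|g\|)\big)+(1-a)(\widetilde M-M_0).
\]
The bound in (C3) follows from (\ref{eq:bil}) and $h\beta\le d$.

{\em The exact flow.} Conditions (C1) and (C4) are classical, and $C_h=e^{-hL}$ gives (C2). The energy estimate for $f-M[f]$, based on (\ref{eq:bil}) and the coercivity of $L$, shows that small complex data $g_0$ give global solutions, holomorphic in $g_0$, with $\|g(t)\|\lesssim\|g_0\|$.

Let $h\le1$, $4\kappa[v]\le\nu$ and $\theta_h=e^{-h\nu}$. The function $G=e^{\kappa t[v]}g$ solves
\[
G'=-(\nu-\kappa[v])G+\Sigma,\qquad\|\nu^{-1/2}\Sigma\|\lesssim\|G\|\,(1+\|\nu^{1/2}G\|).
\]
The energy estimate gives $\|G\|\lesssim\|g_0\|$. Let $I_h$ be the norm of $\nu^{-1/2}\Sigma$ in $L^2(0,h;H)$. Duhamel's formula at fixed $v$ gives
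\[
\|\nu^{1/2}G\|_{L^2(0,h;H)}\lesssim\|g_0\|_d+I_h,\qquad\|\Gamma_h(g_0)\|_*\lesssim I_h .
\]
Hence $I_h\lesssim\|g_0\|(h^{1/2}+\|g_0\|_d+I_h)$, and (C3) follows. For $h>1$ take $\theta_h=0$ and apply this bound on the last unit of time.
\end{proof}

\subsection{Main results}

Let $\cC_h$ be any admissible collision step.

\begin{theorem}\label{th:1}
There are $\delta_0,C>0$ with the following property. For all $\eps\ge0$, $\Delta t>0$ and $f_0\ge0$ with $\delta_\ell(f_0)\le\delta_0$, the solution of (\ref{eq:split}) exists and is nonnegative for all $t\ge0$, and
\[
\sup_x\|f(t)-M_0\|+\int_\R\|\partial_xf(t)\|\,dx\le C\delta_\ell(f_0).
\]
Two such solutions satisfy $\int_\R\|f(t)-\tilde f(t)\|\,dx\le C\|f_0-\tilde f_0\|_{(\ell)}$.
\end{theorem}

\begin{theorem}\label{th:2}
For $\delta_0$ small enough the following holds.
\begin{itemize}
\item[\rm(i)] Let $\eps\to0$ and $\Delta t\to0$ in any manner, with data such that $\delta_\ell(f_0)\le\delta_0$ and $U[f_0]\to U_0$ in $L^1_{\rm loc}$. Then $U[f^{\eps,\Delta t}]\to S_tU_0$ in $C([0,T];L^1_{\rm loc})$ for every $T$, and $f^{\eps,\Delta t}\to M[S_tU_0]$ in $L^1_{\rm loc}([0,\infty)\times\R;H)$.
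\item[\rm(ii)] For $\eps>0$ and $\delta_\eps(f_0)\le\delta_0$, problem (\ref{eq:B}) has a unique solution $f^\eps\in L^\infty_{t,x}(H)$. For $\eps=0$ put $f^\eps=M[S_tU[f_0]]$. Then for all $T,T'>0$ and $\varphi\in L^2(M_0\,dv)$,
\[
\lim_{\Delta t\to0}\ \sup_{0\le\eps\le1}\ \sup_{\delta_\ell(f_0)\le\delta_0}\ \int_0^T\!\!\int_{-T'}^{T'}\big|\langle\varphi\,(f^{\eps,\Delta t}-f^\eps)\rangle\big|\,dx\,dt=0 .
\]
\end{itemize}
\end{theorem}

Part (ii) covers every polynomial moment, in particular the heat flux computed in \cite{DP}. Part (i) with $\eps=0$ is the convergence of the transport-projection scheme
\[
U^{n+1}(x)=\int_{\R^3}m(v)\,M[U^n(x-v_1\Delta t)](v)\,dv .
\]

\section{Stability of dissipative one-step methods}

The notation of this section is independent of the previous ones.

\subsection{Assumptions and statement}

Let $H$ be a real Hilbert space, complexified when necessary, and let $\Pi$ be an orthogonal projection of finite rank $J$. For $q:\R\to H$ put
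\[
|q|_x=\|q\|_{H^1((x-1,x);H)},\qquad|q|_\infty=\sup_x|q|_x,\qquad|q|_1=\int|q|_x\,dx .
\]
We consider the iteration $f^{n+1}=\Phi(f^n)$ under three assumptions.

\medskip\noindent(H1) The map $\Phi$ and a flux $\cJ$ are bounded and holomorphic on a ball $|f|_\infty<r_0$. They are real, vanish at $0$ and commute with translations. Moreover $\Pi(\Phi(f)-f)=-\partial_x\cJ(f)$ and
\[
|D\Phi(f)q|_x+|D\cJ(f)q|_x\le C\sup_ye^{-c|x-y|}|q|_y .
\]
Then $D\Phi(0)$ is a multiplier $\bK(\zeta)$, bounded and holomorphic in a strip $|{\rm Re}\,\zeta|<c$. Here $\zeta$ is the symbol of $\partial_x$.

\medskip\noindent(H2) We have $\bK(0)\Pi=\Pi\bK(0)=\Pi$ and $\|\bK(0)\Pi^\perp\|\le1-c$. For every $\xi_0>0$ there is $c(\xi_0)>0$ such that $\|\bK(i\xi)\|\le1-c(\xi_0)$ for real $|\xi|\ge\xi_0$.

\medskip\noindent(H3) On the range of $\Pi$, the operator $-\Pi\bK'(0)\Pi$ has $J$ real eigenvalues $\lambda_j$ at mutual distance at least $c$. For small $\zeta$, $\bK(\zeta)$ therefore has holomorphic eigenvectors $r_j(\zeta)$ with eigenvalues $e^{\psi_j(\zeta)}$, where
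\[
\psi_j(\zeta)=-\lambda_j\zeta+\mu_j\zeta^2+O(\zeta^3).
\]
We assume $\mu_j\ge c$.

\begin{theorem}\label{th:3}
There are $\delta_0$ and $C$, depending only on $J$ and the constants in {\rm(H1)--(H3)}, with the following property. If $f^0$ is real and $\delta=|f^0|_\infty+|\partial_xf^0|_1\le\delta_0$, then all iterates exist and $|f^n|_\infty\le C\delta$. Every solution of $z^{n+1}=D\Phi(f^n)z^n$ satisfies $|z^n|_1\le C|z^0|_1$. In particular $|\partial_xf^n|_1\le C\delta$.
\end{theorem}

A scheme on a spatial lattice has a periodic symbol and violates (H2), so there is no conflict with \cite{BBJ1,BBJ2}.

We work with functions of $X=(t,x)\in\R^2$ and put $|X|=|t|+|x|$. The letter $\omega$ denotes a kernel $Ce^{-c|X|}1_{t\ge0}$ whose constants may change from line to line. Let $|q|_X$ be the norm of $H^1((t-1,t);H^1((x-1,x);H))$, and let $\mathcal X$ be the space where it is bounded in $X$. For a small $\kappa>0$ put
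\[
q^\sharp(X)=\sup_{Y:\ t_Y\le t_X}e^{-\kappa|X-Y|}|q|_Y .
\]
A linear operator $B$ is {\em local} if $|Bq|_X\le Cq^\sharp(X)$. Taking the envelope twice gives the same envelope, so local operators form a Banach algebra.

By (H1) and Cauchy's estimates, each derivative of $\Phi$ decays exponentially in any one of its arguments. Splitting the arguments into unit cells and taking geometric means gives decay in all of them at once. Hence $\Phi$, acting at each time, is holomorphic on a ball of $\mathcal X$, and
\be\label{eq:multi}
|D^k\Phi(W)[q_1,\dots,q_k]|_X\lesssim q_1^\sharp(X)\cdots q_k^\sharp(X),\qquad k\le4 .
\ee
The same holds for $\cJ$.

\subsection{Constant coefficient operators}

Let $s$ be the symbol of $\partial_t$, and let $\Omega=\{{\rm Re}\,s\ge0,\ \zeta=i\xi\in i\R\}$. By a {\em symbol} we mean a bounded holomorphic function on a tube $\{{\rm Re}\,s>-c,\ |{\rm Re}\,\zeta|<c\}$ that is real for real arguments. It defines a causal operator which is bounded on exponentially weighted Sobolev spaces. This operator is local for small $\kappa$, with norm bounded by a constant times the supremum of the symbol. By Cauchy's estimates, a bound on $\Omega$ persists with an arbitrarily small loss on a thinner tube. We put
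\[
S=e^{-s},\qquad\cL=I-S\bK,\qquad\Lambda=(1+s)^{-6}(1-\zeta^2)^{-6}.
\]
Thus $S$ is the unit delay and $\Lambda$ is a causal mollifier.

\begin{lemma}\label{le:inv}
Let $b$ be a symbol with $\|(b-I)\Pi\|\le1/4$ at the points $(2\pi il,0)$, $l\in\mathbb Z$. For small $\vartheta>0$, $(\cL+\vartheta b)^{-1}$ is a symbol. On $\Omega$ its norm is at most $2/\vartheta$. At distance $\rho$ or more from those points it is at most $C(\rho)$, uniformly as $\vartheta\to0$.
\end{lemma}

\begin{proof}
On $\Omega$ the operator $E=(\cL+\vartheta)^{-1}$ has norm at most $1/\vartheta$. Within distance $\rho$ of the points, compare $\bK(\zeta)$ with $\bK(0)$ and project by $\Pi^\perp$. This gives $\|\Pi^\perp E\|\lesssim1+\rho/\vartheta$, and so $\|\vartheta(b-I)E\|\le1/4+C(\rho+\vartheta)$. Elsewhere $\|E\|\le C(\rho)$: use (H2) if $|\xi|\ge\xi_0$, and perturb from $\xi=0$ if $|\xi|\le\xi_0\ll\rho$. Choosing $\rho$ and then $\vartheta$ small gives $\|\vartheta(b-I)E\|\le1/2$ on $\Omega$, and a Neumann series concludes.
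\end{proof}

Let $\phi_j(\sigma)=-\sigma/\mu_j+O(\sigma^2)$ be the inverse function of $\zeta\mapsto-\psi_j(\zeta)/\zeta-\lambda_j$. We fix a small $r\in(0,1)$ such that $8r$ is less than the gaps between the $\lambda_j$ and Lemma~\ref{le:one} below applies to each $\phi_j$. We now construct a scalar operator $D_j=s+\zeta G_j$ which vanishes only on the branch $s=\psi_j(\zeta)$, and whose flux $G_j$ is close to $\lambda_j$.

For a large constant $\Theta$ put
\[
s'=s+\lambda_j\zeta,\qquad\Delta=s'-\mu_j\zeta^2,\qquad\eta^0=\frac{\zeta}{1+\Theta\Delta}.
\]
The kernel of $\eta^0$ is the $x$-derivative of a damped heat kernel. It has exponential moments and $L^1$ norm $O(\Theta^{-1/2})$. On the branch, $\eta^0=\zeta/(1+O(\Theta\zeta^3))$. This function of $\zeta$ has an inverse $\eta\mapsto\eta+O(\Theta\eta^4)$ on the disc $|\eta|\le c\Theta^{-1/3}$. Let $\eta_j$ be this inverse applied to $\eta^0(s,\zeta)$, and let $G_j=-\psi_j(\eta_j)/\eta_j$. Then $\eta_j=\phi_j(G_j-\lambda_j)$, and near the origin $\eta_j=\zeta$ on the branch. For $\Theta$ large, $G_j-\lambda_j$ has a kernel with exponentially weighted $L^1$ norm at most $r/4$.

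On $\Omega$ we have $G_j=\lambda_j-\mu_j\eta^0(1+O(\Theta^{-1/2}))$, and therefore
\[
D_j=\frac{\Delta(1+\Theta s')+O(\Theta^{-1/2})\,\mu_j\xi^2}{1+\Theta\Delta},\qquad
|D_j|\ge\frac{|\Delta|}{2|1+\Theta\Delta|}.
\]
Here we used $|1+\Theta s'|\ge1$ and $|\Delta|\ge\mu_j\xi^2$. Since $D_j-s'$ is a symbol, $D_j$ is bounded below on a thin tube outside a small ball about the origin. In that ball it is an invertible multiple of $s-\psi_j(\zeta)$. We can thus divide by $D_j$ any symbol that vanishes on the branch near the origin. In the same way,
\be\label{eq:div}
\zeta=\phi_j(G_j-\lambda_j)+a_jD_j,\qquad a_j\ \hbox{holomorphic},\quad|a_j|\lesssim1+|\zeta| .
\ee

Let $G={\rm diag}(G_j)$ and $\cD_0={\rm diag}(D_j)$, and let $\sR_0$ have the columns $r_j(\eta_j)$. By division there is a symbol $\sC$ with
\be\label{eq:inter}
\cL\sR_0=\sC\cD_0 .
\ee
Let $\pi q\in\mathbb C^J$ be the coordinates of $\Pi q$ in the basis $r_j(0)$. At $\zeta=0$ we have $\sC\pi=s^{-1}(1-e^{-s})\Pi$. Hence Lemma~\ref{le:inv} applies to $b=\Lambda^2\sC\pi+s(1+s)^{-1}(1-\zeta^2)^{-1}$. Putting
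\[
\cP=(\cL+\vartheta b)^{-1},\qquad\cY=\vartheta\pi\cP,\qquad\cZ=\vartheta(1+s)^{-1}(1-\zeta^2)^{-1}\cP,
\]
we obtain
\be\label{eq:bez}
I=\cL\cP+\sC\Lambda^2\cY+\cZ\partial_t .
\ee
By the bounds of the lemma, $\sup_\Omega\|\zeta\cZ\|\to0$ as $\vartheta\to0$. We fix $\vartheta$ and the tube so that
\be\label{eq:small}
\sup\|\zeta\cZ\|\cdot\sup\|G\|\le1/2 .
\ee
At $\zeta=0$ the symbol $\cP$ commutes with $\Pi$. Therefore $\cY\Pi^\perp=\zeta\cY_1$ for some symbol $\cY_1$.

\subsection{A reduced equation in continuous time}

Let $\cN=\Phi-D\Phi(0)$ and $\cV(W)=\cY_1D\cN(W)-\cY\big(D\cJ(W)-D\cJ(0)\big)$. Conservation gives
\be\label{eq:cons}
\cY\cN(W)=\cV(W)W_x,\qquad\cY D\cN(W)=\partial_x\cV(W),
\ee
where the last expression is a composition of operators. For a small function $V$ with values in $\mathbb C^J$ and $V,V_x\in\mathcal X$, we look for $W\in\mathcal X$ and local operators $B,F_1$ such that
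\be\label{eq:fix}
\begin{aligned}
W&=\sR_0V+S\cP\Sigma,&\qquad\Sigma&:=\cN(W)+AV_x,\\
B&=D\cN(W)(\sR_0+S\cP B)+\partial_xA,& A&:=-\cZ B\widehat F,\\
F_1&=-\cV(W)(\sR_0+S\cP B)-\cY A,&\widehat F&:=G+S\Lambda^2F_1 .
\end{aligned}
\ee
The term $A$ is the correction required by the discreteness of time.

For $V=0$ the zero triple is a solution. The linearization there is triangular, with diagonal entries $I$, $B\mapsto B+(\partial_x\cZ)BG$ and $I$. It is invertible by (\ref{eq:small}). The implicit function theorem gives a solution that is holomorphic in $V$ and covariant under all translations of $\R^2$.

This solution depends locally on $V$. For a variation $\dot V$ put $\varpi=\dot V^\sharp+(\dot V_x)^\sharp$. We claim that
\be\label{eq:dep}
|\dot W|_X\lesssim\varpi(X),\qquad|\dot Bq|_X+|\dot F_1q|_X+|\dot Aq|_X\lesssim\varpi(X)\|q\|_{\mathcal X}.
\ee
Indeed, bounds of this form are preserved under composition with local operators on either side. By (\ref{eq:multi}), the differentiated system is a small perturbation of the triangular one also in the norms given by the best constants in (\ref{eq:dep}). The Neumann series that solves it therefore converges in these norms. In particular the solution depends on $V$ causally.

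Now take $V=\Lambda u$, with $u$ real and $\|u\|_{L^\infty}\le\delta'$ small. Define
\[
F=G+S\Lambda F_1\Lambda,\qquad\cD=\partial_t+\partial_xF,\qquad\sR=(\sR_0+S\cP B)\Lambda,\qquad e=u_t+Fu_x .
\]
Note that $\widehat F\Lambda=\Lambda F$. The operator $F_1\Lambda$ has a kernel bounded by $\delta'\omega$. For a function $p$ with values in $\R^J$ put
\begin{align*}
j_p(Y,Y')&=u_t(Y)\otimes p(Y')+u_x(Y)\otimes(Fp)(Y'),\\
\fn_p(X)&=\iint\omega(X-Y)\,\omega(X-Y')\,|j_p(Y,Y')|\,dY\,dY' .
\end{align*}
When $e=0$ and $p=u_x$, the tensor $j_p$ is a Jacobian, and it vanishes on travelling waves.

Let $E$ be one of $A,B,F_1$. By covariance the commutators $E_t=[\partial_t,E]$ and $E_x=[\partial_x,E]$ equal $DE[\Lambda u_t]$ and $DE[\Lambda u_x]$. The bilinear map $(\dot u,p)\mapsto DE[\Lambda\dot u]\Lambda p$ has a kernel that decays exponentially in the first argument by (\ref{eq:dep}), and in the second by Cauchy's estimate. It is thus bounded by $\omega(X-Y)\omega(X-Y')$, and
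\be\label{eq:null}
|(E_t+E_x\widehat F)\Lambda p|_X\lesssim\fn_p(X).
\ee

We now compute the residual of $W$. Differentiation of (\ref{eq:fix}) gives
\[
(I-D\cN S\cP)(\Sigma_x-BV_x)=0,\qquad(I-D\cN S\cP)(\Sigma_t-BV_t)=A_tV_x-A_xV_t .
\]
The first identity yields $W_x=\sR u_x$, and then $\cY\Sigma=-F_1V_x$ by (\ref{eq:cons}). In the second we insert $V_t=\Lambda e-\widehat FV_x$. By (\ref{eq:null}), the function $\Xi=\Sigma_t-BV_t$ satisfies $|\Xi|_X\lesssim\fn_{u_x}+\delta'\omega*|e|$. From (\ref{eq:inter}) and (\ref{eq:bez}) we get
\[
\cL W=S\cN(W)+\sC\Lambda e+S(AV_x-\cZ\Sigma_t),
\]
and the definition of $A$ gives $AV_x-\cZ\Sigma_t=-\cZ(B\Lambda e+\Xi)$.

For the linearized equation, (\ref{eq:cons}) gives $\cY B=-\partial_xF_1$. Also
\[
\partial_t(B\Lambda p)=B\Lambda\cD p-\partial_x(B\widehat F\Lambda p)+(B_t+B_x\widehat F)\Lambda p .
\]
The same computation then yields
\[
\cL\sR p=SD\cN(W)\sR p+\sC\Lambda\cD p-S\cZ\big(B\Lambda\cD p+(B_t+B_x\widehat F)\Lambda p\big).
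\]
We have proved the following, where $O(g)$ denotes a function $q$ with $|q|_X\lesssim g(X)$.

\begin{lemma}\label{le:red}
We have $W_x=\sR u_x$ and
\begin{align}
W-S\Phi(W)&=\sC\Lambda e+S\,O(\delta'\omega*|e|+\fn_{u_x}),\label{eq:I}\\
\sR p-SD\Phi(W)\sR p&=\sC\Lambda\cD p+S\,O(\delta'\omega*|\cD p|+\fn_p).\label{eq:II}
\end{align}
Up to time $T+1$, the operator $F$ depends only on the values of $u$ for $t\le T$.
\end{lemma}

\subsection{A single family of waves}

Let $\sG$ be $r$ times the backward shift on real $\ell^2$, so that $(\sG\gamma)_k=r\gamma_{k+1}$ for $k\ge0$. Let $\phi(\sigma)=-\sigma/\mu+O(\sigma^2)$, $\mu>0$, be holomorphic near $0$ and real on the real axis. For $t\le T$ we consider the system
\be\label{eq:one}
\gamma_t+\sG\gamma_x=q_0,\qquad\gamma_x=\phi(\sG)\gamma+\cB\gamma+q_1 .
\ee
Here $\cB$ is a real scalar integral operator acting on each component, with causal kernel bounded by $\delta_1e^{-\kappa|X-Y|}$. Solutions are $C^1$, vanish for $t\le0$, and are integrable together with their gradients. We put $|q|=|q_0|+|q_1|$ and $\bS=\int|q|\,dX$.

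\begin{lemma}\label{le:one}
Let $r$ be small, depending on $\phi$. For each $\kappa\in(0,1]$ there is $\delta_1>0$ such that the following holds, uniformly in $T$.
\begin{itemize}
\item[\rm(a)] The function $m=|\gamma|$ satisfies $m_t+\mathsf J_x\le\cE$, where $|\mathsf J|\le2rm$, $\cE\ge0$ and $\int\cE\,dX\lesssim\bS$. In particular $\sup_t\int m\,dx\lesssim\bS$.
\item[\rm(b)] If $\tilde\gamma$ is a second solution, whose sources have norm $\tilde\bS$, then the tensor $w(X,Y)=\gamma(X)\otimes\tilde\gamma(Y)-\tilde\gamma(X)\otimes\gamma(Y)$ satisfies
\[
\iint e^{-\kappa|X-Y|/2}|w|\,dX\,dY\lesssim\bS\tilde\bS .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The constants $C,c$ depend only on $r$ and $\phi$. We choose $\epsilon\ll\min(\kappa,r)$, and then $\delta_1$ much smaller. Constants implied by $\lesssim$ may depend on $\kappa$ and $\epsilon$. Steps 1 and 2 use only $\|\sG\|\le r$, so they hold in any Hilbert space.

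{\em Step 1: a pointwise inequality.} Where $\gamma\ne0$, let $\hat\gamma=\gamma/m$ and let $P_X$ be the projection orthogonal to $\gamma(X)$. Put
\[
\sigma=(\hat\gamma,\sG\hat\gamma),\quad y=(\sG-\sigma)\hat\gamma,\quad\alpha=(|\sigma|-\epsilon)_+,\quad a^2=|y|^2+\alpha^2,\quad D=ma^2 .
\]
Thus $ma=\min_{|\tau|\le\epsilon}|(\sG-\tau)\gamma|$ and $a\le1$. Where $\gamma=0$ we set $a=0$. The quantities differentiated below are Lipschitz functions of $\gamma$, so the computations hold almost everywhere.

We have $\phi(\sG)\hat\gamma=\phi(\sigma)\hat\gamma+\phi[\sG,\sigma]y$, where the divided difference $\phi[\sG,\sigma]$ equals $-1/\mu+O(r)$. Let $b=\cB\gamma+q_1$. Since $y\perp\hat\gamma$,
\[
m_t+(\sigma m)_x=(\hat\gamma,q_0)+(\gamma_x,y)\le|q_0|-cm|y|^2+a|P_Xb| .
\]
Moreover $m_x=m\phi(\sigma)+O(m|y|+|b|)$ and $m\sigma_x=O(m|y|+|P_Xb|)$. The function $\chi(\sigma)=-\alpha^2\,{\rm sign}\,\sigma$ satisfies $\chi\phi\ge c\epsilon\alpha^2$. By Young's inequality,
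\[
(m\chi)_x\ge c\epsilon m\alpha^2-C\epsilon^{-1}m|y|^2-C(a^2|b|+a|P_Xb|).
\]
With $\mathsf J=m(\sigma-c'\epsilon\chi)$ and $c'$ small, we obtain
\be\label{eq:len}
m_t+\mathsf J_x+c\epsilon^2D\le\cE:=C\big(|q|+a^2|\cB\gamma|+a|P_X\cB\gamma|\big).
\ee

{\em Step 2: the nonlocal terms.} Let $0<\varpi(t)\le1$ satisfy $\varpi(t)\le e^{\kappa|t-t'|/2}\varpi(t')$. Put $\bD=\int\varpi D\,dX$ and $\bS_\varpi=\int\varpi|q|\,dX$. We claim that
\be\label{eq:err}
\int\varpi\cE\,dX\lesssim\delta_1\bD+\bS_\varpi .
\ee
By (\ref{eq:one}), $\gamma_t=-\sG\phi(\sG)\gamma-\cB\sG\gamma+q_0-\sG q_1$. At each point $\sG\gamma=\tau\gamma+O(ma)$ with $|\tau|\le\epsilon$. A constant orthogonal projection $P$ commutes with $\cB$, and so
\be\label{eq:grad}
|\nabla P\gamma|\le C(\epsilon|P\gamma|+ma+|q|)+C\delta_1\omega_\kappa*(|P\gamma|+ma),
\ee
where $\omega_\kappa=e^{-\kappa|X|}1_{t\ge0}$. For shifts $Z$ with nonnegative time component define
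\[
E(Z)=\int\varpi(t)\Big(a(X)^2|\gamma(X-Z)|+a(X)|P_X\gamma(X-Z)|\Big)dX .
\]
Then $E(0)=\bD$, and $E_*=\sup_Ze^{-\kappa|Z|/2}E(Z)$ is finite. Apply (\ref{eq:grad}) at $X-Z$ with $P=I$ and with $P=P_X$, and use
\[
a(X)\,(ma)(X-Z)\le\epsilon\,a(X)^2m(X-Z)+\epsilon^{-1}D(X-Z).
\]
This gives
\[
|\nabla E(Z)|\le Ce^{\kappa|Z|/2}\big((\epsilon+\delta_1\kappa^{-2})E_*+\epsilon^{-1}\bD+\bS_\varpi\big).
\]
Integration along rays costs a factor $C/\kappa$, so the term $E_*$ is absorbed and $E_*\lesssim\bD+\bS_\varpi$. The nonlocal terms in $\int\varpi\cE$ are at most $C\delta_1\int\omega_\kappa E\,dZ$. This proves (\ref{eq:err}). Taking $\varpi=1$ and integrating (\ref{eq:len}) proves (a).

{\em Step 3: two solutions.} For fixed $Y=(t',x')$, the tensor $w$ solves (\ref{eq:one}) in $X$ with $\sG\otimes I$ in place of $\sG$. For fixed $X$ it solves (\ref{eq:one}) in $Y$ with $I\otimes\sG$. Let $a_i$ and $D_i=|w|a_i^2$, $i=1,2$, be the corresponding quantities. We use the weight $\varpi=e^{-\kappa|t-t'|/2}$. By (a), the sources have weighted integral $\lesssim\bS\tilde\bS$.

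Add the two inequalities (\ref{eq:len}), multiply by $\varpi$, and integrate over $t,t'\le T$. Since $(\partial_t+\partial_{t'})\varpi=0$ and the boundary terms are nonnegative, (\ref{eq:err}) gives
\be\label{eq:two}
\iint\varpi\,(D_1+D_2)\,dX\,dY\lesssim\bS\tilde\bS .
\ee

For a sequence $\xi$ and $|\tau|\le r/2$ we have $|\xi|\le2|\xi_0|+(2/r)|(\sG-\tau)\xi|$. Apply this in both factors of $w$, and use $|w|a_i\le\epsilon|w|+D_i/\epsilon$. We get
\be\label{eq:w00}
|w|\le C|w_{00}|+C\epsilon^{-1}(D_1+D_2).
\ee
At a fixed midpoint of $X$ and $Y$, the difference $Z=X-Y$ ranges over a symmetric strip, and $w_{00}$ is odd in $Z$. It thus has mean zero for the product weight $e^{-\kappa|Z|/2}$. The $L^1$ Poincar\'e inequality for this weight has constant $C/\kappa$. Let $I$ be the integral in (b). From (\ref{eq:w00}), the Poincar\'e inequality, (\ref{eq:grad}) with $P=I$, and (\ref{eq:two}), we find
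\[
I\le C\kappa^{-1}(\epsilon+\delta_1\kappa^{-2})\,I+C(\kappa,\epsilon)\,\bS\tilde\bS .
\]
The first term is absorbed, which proves (b).
\end{proof}

\subsection{Proof of Theorem \ref{th:3}}

We couple the reduced equation to the iteration by a feedback. Set $f^n=z^n=0$ for $n<0$ and $u=p=0$ for $t\le0$. With $\boldsymbol\delta_n$ the Dirac mass at time $n$, define $u$ and $p$ by
\be\label{eq:feed}
\begin{aligned}
u_t+Fu_x&=e:=\tilde\vartheta\Lambda\sum_n\boldsymbol\delta_n\,\pi\rho^n,&\qquad\rho^n&=f^n-W(n),\\
\cD p&=e_p:=\tilde\vartheta\Lambda\sum_n\boldsymbol\delta_n\,\pi\dot\rho^n,&\dot\rho^n&=z^n-(\sR p)(n).
\end{aligned}
\ee
We may assume that $z$ is real. Because of the delay in $F-G$, the solution for $t\le T$, with $T$ an integer, determines it for $t\le T+1$ by inversion of $\cD_0$, provided $u$ is small for $t\le T$. The factor $\Lambda$ makes $u$ and $p$ of class $C^2$, and $u_x$ and $p$ are integrable on bounded time intervals together with their gradients. If $z=\partial_xf$, then $p=u_x$, because $W_x=\sR u_x$.

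By Poisson summation, the values of $\sC\Lambda e$ at integer times are $\tilde\vartheta\tilde b\rho$, where
\[
\tilde b(s,\zeta)=\sum_l(\Lambda^2\sC\pi)(s+2\pi il,\zeta),\qquad\tilde b(0,0)=\Pi .
\]
We fix $\tilde\vartheta$ by Lemma~\ref{le:inv}. Then $(\cL+\tilde\vartheta\tilde b)^{-1}$ is a periodic symbol, so it acts on sequences with an exponentially decaying causal kernel.

With $c$ smaller than all the decay rates that occur in $\fn_p$, put
\[
\bN_p(T)=\iint_{t,t'\le T}e^{-c|Y-Y'|}|j_p(Y,Y')|\,dY\,dY' .
\]
Up to time $T$, the quantities $\sup\fn_p$, $\int\fn_p\,dX$ and $\sum_n\int\fn_p(n,x)\,dx$ are all $\lesssim\bN_p(T)$. We prove by induction on $T$ that, for a large constant $K$,
\be\label{eq:ind}
\sup_{t\le T}\|u(t)\|_{L^\infty}\le\delta':=K\delta,\qquad\bN_{u_x}(T)\le\delta .
\ee
This is trivial for $T=0$. The constants below do not depend on $K$ or $T$ as long as $\delta'$ is small.

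\paragraph{Step 1: the mismatch.}
Subtracting (\ref{eq:I}) from the iteration gives, at integer times,
\[
(\cL+\tilde\vartheta\tilde b)\rho=f^01_{n=0}+S\big(\cN(W+\rho)-\cN(W)\big)+S\,O(\delta'\omega*|e|+\fn_{u_x}).
\]
The terms on the right that contain $\rho$ or $e$ involve only earlier times and carry a factor $O(\delta')$. They are absorbed by induction on $n$, and
\be\label{eq:rho}
|\rho^n|_x\lesssim\delta e^{-cn}+\fn_{u_x}(n,x)\lesssim\delta,\qquad n\le T .
\ee
Hence $|f^n|_\infty\lesssim\delta'$. For $t\le T+1$ we also get
\be\label{eq:e}
|e|\lesssim\delta e^{-ct}+e_1,\qquad\int e_1\,dX\lesssim\delta .
\ee
In the same way (\ref{eq:II}) gives
\begin{align*}
(\cL+\tilde\vartheta\tilde b)\dot\rho={}&z^01_{n=0}+SD\cN(f)\dot\rho+S\big(D\cN(f)-D\cN(W)\big)\sR p\\
&+S\,O(\delta'\omega*|e_p|+\fn_p).
\end{align*}
The third term on the right is bounded by a product of exponential averages of $|\rho|$ and $|p|$. Using (\ref{eq:rho}) we obtain
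\be\label{eq:Sp}
\bS_p:=\sum_{n\le T}|\dot\rho^n|_1+\bN_p(T)\lesssim|z^0|_1+\delta\sup_{t\le T}\|p(t)\|_{L^1}+\bN_p(T).
\ee

\paragraph{Step 2: decomposition into families.}
We work on $t\le T+1$. Outside the discs $|\tau-\lambda_j|<r/2$, the resolvent $(\tau-F)^{-1}$ exists. It differs from $(\tau-G)^{-1}$ by an operator with kernel $O(\delta'\omega)$. Let $p_\tau=(\tau-F)^{-1}p$, for $\tau$ on the boundary circles. Since $[\cD,F]=F_t+F_xF$,
\[
\cD p_\tau=(\tau-F)^{-1}\big(e_p+(F_t+F_xF)p_\tau\big).
\]
The resolvent commutes with $F$. The proof of (\ref{eq:null}) therefore shows that $(F_t+F_xF)p_\tau=S\Lambda\,O(\fn_p)$. Also $(\tau-F)^{-1}\Lambda=\Lambda(\tau-G-SF_1\Lambda^2)^{-1}$. Thus $\cD p_\tau$ is $\Lambda$ applied to a measure of mass $\lesssim\bS_p$.

Let $P_j$ be the spectral projection of $F$ for the $j$-th disc, so that $\sum_jP_j=I$. Let $\iota_j$ be the $j$-th coordinate vector. Then $P_j=\iota_j\iota_j^*+O(\delta'\omega)$. Every $g$ in the range of $P_j$ is recovered from its $j$-th component:
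\[
g=R_j\iota_j^*g,\qquad R_j=(I-P_j+\iota_j\iota_j^*)^{-1}\iota_j=\iota_j+O(\delta'\omega).
\]
Define $\gamma^j=(\gamma^j_k)_{k\ge0}$ by
\[
\gamma^j_k=\iota_j^*\,r^{-k}(F-\lambda_j)^kP_jp=\frac1{2\pi i}\oint_{|\tau-\lambda_j|=r/2}\Big(\frac{\tau-\lambda_j}r\Big)^k\iota_j^*p_\tau\,d\tau .
\]
The factor $2^{-k}$ shows that $\gamma^j$ takes values in $\ell^2$ and has the regularity required in Lemma~\ref{le:one}. For measures $\nu_k$ of mass $\lesssim2^{-k}\bS_p$ we have
\begin{align*}
\partial_t\gamma^j_k+\partial_x(\lambda_j\gamma^j_k+r\gamma^j_{k+1})&=\Lambda\nu_k,\\
D_j\gamma^j_k&=\Lambda\nu_k-\partial_x\iota_j^*(F-G)R_j\gamma^j_k .
\end{align*}
Moreover
\[
(\phi_j(\sG)\gamma^j)_k=\iota_j^*\phi_j(F-\lambda_j)P_jR_j\gamma^j_k=\big(\phi_j(G_j-\lambda_j)+O(\delta'\omega)\big)\gamma^j_k,
\]
where the operator acting on $\gamma^j_k$ does not depend on $k$. The kernels of $a_j\Lambda$ and $a_j\partial_x\Lambda$ are bounded by $\omega$. Hence (\ref{eq:div}) gives
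\[
\partial_x\gamma^j=\phi_j(\sG)\gamma^j+\cB_j\gamma^j+(a_j\Lambda\nu_k)_k ,
\]
with a scalar operator $\cB_j$ of kernel $O(\delta'\omega)$. In the frame moving with speed $\lambda_j$ this is system (\ref{eq:one}), with sources of norm $\lesssim\bS_p$. Since
\be\label{eq:dec}
p=\sum_jR_j\gamma^j_0,\qquad Fp=\sum_jR_j(\lambda_j\gamma^j_0+r\gamma^j_1),
\ee
Lemma~\ref{le:one}(a) yields
\be\label{eq:pL1}
\sup_{t\le T+1}\|p(t)\|_{L^1}\lesssim\bS_p .
\ee

\paragraph{Step 3: interactions.}
From now on $\gamma^j$ denotes the sequence associated with $u_x$, and $\tilde\gamma^j$ the one associated with $p$. By (\ref{eq:feed}),
\[
j_p=e\otimes p+u_x\otimes Fp-Fu_x\otimes p .
\]
By (\ref{eq:e}) and (\ref{eq:pL1}), the first term contributes $O(\delta\bS_p)$ to $\bN_p(T+1)$. In the other two we insert (\ref{eq:dec}). The operators $R_j$ only reduce the decay rate of the weight, and Lemma~\ref{le:one} allows any rate.

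Consider two different families, say $\lambda_i>\lambda_j$. By Lemma~\ref{le:one}(a), the densities $|\gamma^i|$ and $|\tilde\gamma^j|$ move with speeds that differ by at least $4r$. Differentiating $\iint_{x<x'}|\gamma^i(t,x)||\tilde\gamma^j(t,x')|\,dx\,dx'$ in time gives $\int|\gamma^i||\tilde\gamma^j|\,dX\lesssim\bS_{u_x}\bS_p$. The same bound holds after any translation of one factor. So these terms contribute $O(\bS_{u_x}\bS_p)$.

Within one family the terms with $\lambda_j$ cancel. What remains is $rR_j\otimes R_j$ applied to
\begin{align*}
\gamma_0(Y)\tilde\gamma_1(Y')-\gamma_1(Y)\tilde\gamma_0(Y')={}&\big[\gamma_0(Y)\tilde\gamma_1(Y')-\tilde\gamma_0(Y)\gamma_1(Y')\big]\\
&-\big[\gamma_1(Y)\tilde\gamma_0(Y')-\tilde\gamma_0(Y)\gamma_1(Y')\big].
\end{align*}
The first bracket is a component of the tensor $w$ for the pair $(\gamma,\tilde\gamma)$. The second is a component of $w$ for the pair $(\sG\gamma/r,\tilde\gamma)$, and $\sG\gamma/r$ also solves (\ref{eq:one}). Lemma~\ref{le:one}(b) applies to both. Altogether,
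\be\label{eq:N}
\bN_p(T+1)\lesssim(\delta+\bS_{u_x})\,\bS_p .
\ee

\paragraph{Step 4: conclusion.}
Take first $z=\partial_xf$. Then (\ref{eq:ind}), (\ref{eq:Sp}) and (\ref{eq:pL1}) give $\bS_{u_x}\lesssim\delta$. By (\ref{eq:N}), $\bN_{u_x}(T+1)\le C\delta^2\le\delta$. By (\ref{eq:pL1}), the oscillation of $u(t)$ is $O(\delta)$ for $t\le T+1$.

Average the identity $u(t)=\int_0^t(e-Fu_x)\,dt'$ over an interval in $x$ whose length tends to infinity. The integrable terms $e_1$ and $Fu_x$ do not contribute, so the average is $O(\delta)$ by (\ref{eq:e}). Hence $\|u(t)\|_{L^\infty}\le C\delta$, and the induction closes with $K=C$.

For general $z$, (\ref{eq:Sp}), (\ref{eq:pL1}) and (\ref{eq:N}) give $\bS_p\lesssim|z^0|_1+\delta\bS_p$. Therefore $|z^n|_1\le|(\sR p)(n)|_1+|\dot\rho^n|_1\lesssim|z^0|_1$. \hfill$\Box$

\section{Application to the splitting methods}

We return to the notation of Sections 2 and 3.

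\subsection{Uniform stability}

We measure $x$ in units of $\ell$, so that one step is $\mathcal T_{\hb}\cC_h$. With $N=\lceil1/\hb\rceil$ put
\[
\Phi(g)=(\mathcal T_{\hb}\cC_h)^{2N}(M_0+g)-M_0 .
\]
Note that $1\le N\hb\le2$. We verify (H1)--(H3) uniformly in $h$.

\paragraph{Locality.}
Consider a recursion $q_{n+1}=\mathcal T_{\hb}(\theta_hq_n+s_n)$, and let $w=e^{-\kappa|x-y|}$. At fixed $v$, transport increases the norm of $L^2(w^2dx)$ by at most the factor $e^{\kappa\hb[v]}$. By (C3), $e^{\kappa\hb[v]}\theta_h\le1-cd$. Young's inequality gives
\[
\int w^2\big(\|q_{n+1}\|^2+c\|q_n\|_d^2\big)dx\le\int w^2\big(\|q_n\|^2+C\|s_n\|_*^2\big)dx,
\]
and the same for the $x$-derivatives. Let $|\cdot|_{x,d}$ and $|\cdot|_{x,*}$ be the local $H^1$ norms built on $\|\cdot\|_d$ and $\|\cdot\|_*$, and put
\[
[q]_{x,n}^2=\max_{i\le n}|q_i|_x^2+\sum_{i\le n}|q_i|_{x,d}^2 .
\]
Summation over the steps gives
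\be\label{eq:en}
[q]_{y,n}^2\lesssim\int e^{-2\kappa|x-y|}\Big(|q_0|_x^2+\sum_{i<n}|s_i|_{x,*}^2\Big)dx .
\ee
Cauchy's estimates applied to (C3) give, for small $g$,
\begin{align*}
\|D\Gamma_h(g)q\|_*&\lesssim\|q\|(\hb^{1/2}+\|g\|_d)+\|g\|\|q\|_d,\\
\|D^2\Gamma_h(g)[q,q']\|_*&\lesssim\|q\|\|q'\|(\hb^{1/2}+\|g\|_d)+\|q\|_d\|q'\|+\|q\|\|q'\|_d .
\end{align*}
Since $H^1\subset L^\infty$ on a unit interval, it follows that
\[
|D\Gamma_h(g)q|_{x,*}\lesssim|q|_x(\hb^{1/2}+|g|_{x,d})+|g|_x|q|_{x,d}.
\]
The same bound with $q=g$ holds for $\Gamma_h(g)$.

Let $M_0+g_n$ be the iterates and $G_n=\sup_x[g]_{x,n}$. Then (\ref{eq:en}) yields
\[
G_n^2\lesssim G_0^2+\hb\sum_{i<n}G_i^2+G_{n-1}^4 .
\]
By Gronwall's lemma, $G_n\lesssim G_0$ for $n\le2N$ and small complex data. For the linearized recursion, the quantity $P_n=\sup_xe^{-\kappa|x-y|/2}[q]_{x,n}$ satisfies
\[
P_n^2\lesssim P_0^2+\hb\sum_{i<n}P_i^2+G_n^2P_n^2,
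\]
so $P_n\lesssim P_0$. These estimates also hold when the last transport step is incomplete. They prove (H1), with the flux
\[
\cJ(g)=\sum_{n<2N}\int_0^{\hb}\Pi v_1\mathcal T_\tau\big(\cC_h(M_0+g_n)-M_0\big)\,d\tau .
\]

\paragraph{Dissipation.}
We have $\bK(\zeta)=(e^{-\hb\zeta v_1}C_h)^{2N}$, and $C_h\Pi=\Pi C_h=\Pi$ by (C1). The conditions on $\bK(0)$ follow from (C2). The operator $-\Pi\bK'(0)\Pi=2N\hb\,\Pi v_1\Pi$ has the eigenvalues $0$ and $\pm2N\hb\sqrt{5/3}$.

Let $E=e^{-i\hb\xi v_1}$, $g_n=(EC_h)^ng_0$, and $\Delta^2=\hb\sum_{n<2N}\|\Pi^\perp g_n\|^2$. By (C2), $\Delta^2\lesssim\|g_0\|^2-\|g_{2N}\|^2$. Choose $n<N$ with $\|\Pi^\perp g_n\|^2+\|\Pi^\perp g_{n+N}\|^2\le\Delta^2$, and put $\varphi=\Pi^\perp E^N\Pi g_n$. We take the scalar product of $\varphi$ with
\[
g_{n+N}=E^Ng_n+\sum_{i=0}^{N-1}E^{N-i}(C_h-I)\Pi^\perp g_{n+i}.
\]
By (C3), $|((C_h-I)q,q')|\lesssim\hb\|q\|\,\|[v]^kq'\|$. We obtain
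\be\label{eq:obs}
\|\varphi\|^2\lesssim\Delta\,\|[v]^k\varphi\|\lesssim\Delta\min(|\xi|,1)\,\|\Pi g_n\| .
\ee

For $|\xi|\ge\xi_0$ we have $\|\varphi\|\ge c(\xi_0)\|\Pi g_n\|$. Indeed, for $\xi\neq0$ the multiplier $E^N$ maps no nonzero element of the range of $\Pi$ into that range, and $\Pi E^N\Pi\to0$ as $|\xi|\to\infty$. Thus $\|g_{2N}\|\le\|g_n\|\le C(\xi_0)\Delta$, which proves (H2).

For small $\xi$ take $g_0=r_j(i\xi)$. Then $g_n=r_j(0)+O(\xi)$ and
\[
\varphi=-i\xi N\hb\,\Pi^\perp v_1r_j(0)+O(\xi^2).
\]
The vector $\Pi^\perp v_1r_j(0)$ is not zero, since otherwise $r_j(0)$ would be an eigenfunction of multiplication by $v_1$. This is the coupling condition of Shizuta and Kawashima \cite{SK}. Now (\ref{eq:obs}) gives $\Delta\gtrsim|\xi|$, hence $\mu_j\ge c$. This proves (H3).

\medskip
In the scaled variable, $|g|_1\lesssim\|g\|_{(1)}$. Theorem~\ref{th:3} thus gives the first bound of Theorem~\ref{th:1} at the end of each block of $2N$ steps, and the locality estimates give it in between. The second bound follows by integrating the linearized estimate along the segment from $f_0$ to $\tilde f_0$. Nonnegativity follows from (C1). \hfill$\Box$

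\subsection{Uniform convergence}

\paragraph{The fluid limit.}
On functions independent of $x$, the block map fixes Maxwellians and conserves moments. By (C2) and Cauchy's estimates, it reduces $\|f-M[f]\|$ by a fixed factor near $M_0$. By (H1), the value of a block at $x$ differs from its value on the constant datum $f(x)$ by an exponential average of $|\partial_xf|_y$ about $x$. We iterate this inequality and use Theorem~\ref{th:3}. In the original variables we get
\be\label{eq:loc}
\int_{-T'}^{T'}\|f(t)-M[f(t)]\|\,dx\lesssim\delta_0\,(T'e^{-ct/\ell}+\ell).
\ee
By (C1) the numerical solution satisfies, in the sense of distributions,
\[
\partial_tU[f]+\partial_x\langle v_1mf\rangle=0,\qquad\partial_t\langle f\log f\rangle+\partial_x\langle v_1f\log f\rangle\le0 .
\]
So $U[f]$ is bounded in BV and uniformly Lipschitz in time with values in $L^1$. As $\ell\to0$, a subsequence converges in $C([0,T];L^1_{\rm loc})$ to some $U$. By (\ref{eq:loc}), $f\to M[U]$ in $L^1_{\rm loc}(H)$. The entropy and its flux are bounded and continuous on bounded sets of nonnegative functions in $H$, because $|f\log f|\lesssim f^2+\sqrt f$. Hence $U$ is an entropy solution of (\ref{eq:E}) with small total variation. If the data equal $M_0$ outside a fixed interval, the theorem of Bressan and Guerra gives $U(t)=S_tU_0$.

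In general, replace $f_0$ by $M_0+\chi(x/X_0)(f_0-M_0)$, where $X_0\ge1$ and $\chi$ is a smooth cutoff equal to $1$ on $[-1,1]$. This increases $\delta_\ell$ by at most a fixed factor. By (H1), it changes $f(t,x)$ by at most $C^{1+t/\ell}e^{-c(X_0-|x|)/\ell}$. For $X_0$ large this tends to $0$ on any given bounded set. The limit is thus identified in all cases, and Theorem~\ref{th:2}(i) follows.

\paragraph{The kinetic limit.}
Let $\Delta t\to0$ and $\eps\to\eps_*>0$, with data whose moments converge in $L^1_{\rm loc}$. For $\varphi\in C_c(\R^3)$, (C4) gives
\[
\partial_t\langle\varphi f\rangle+\partial_x\langle v_1\varphi f\rangle=\frac{\Delta t}\eps\sum_n\boldsymbol\delta_{n\Delta t}\big(\langle\varphi Q(f,f)\rangle+o(1)\big).
\]
Together with the BV bound, this shows that along a subsequence all the moments $\langle\varphi f\rangle$ converge in $L^\infty(0,T;L^1_{\rm loc})$. The quadratic form $\langle\varphi Q(f,f)\rangle$ is Hilbert-Schmidt on $H$. It is therefore a uniform limit, on bounded sets, of finite sums of products of moments. So the limit solves (\ref{eq:B}) with $\eps=\eps_*$ and belongs to $L^\infty_{t,x}(H)$.

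Such a solution is unique. If $q$ is the difference of two of them and $y(t)=\iint e^{-|x|}|q|\,dv\,dx$, then for every $R\ge1$
\[
y(t)\le C\int_0^t\!\!\iint e^{-|x|}[v]\,|q|\,dv\,dx\,dt'\le C\int_0^t\big(Ry(t')+e^{-R^2/8}\big)\,dt' .
\]
Hence $y(t)\le Cte^{CRt-R^2/8}$, which tends to $0$ as $R\to\infty$. In particular $f^\eps$ exists, and it is the limit of the scheme for fixed $\eps$ and $f_0$.

\paragraph{Uniformity.}
Suppose that the limit in Theorem~\ref{th:2}(ii) fails along a sequence $(\eps_i,\Delta t_i,f_{0,i})$ with $\Delta t_i\to0$. By the previous paragraph, or by part (i) when $\eps_i=0$, we may replace $f^{\eps_i}$ by the numerical solution with the same datum and a much smaller step. Passing to a subsequence, we may assume that $\eps_i\to\eps_*$ and that all moments of $f_{0,i}$ converge in $L^1_{\rm loc}$. The moments of the two numerical solutions then have the same limit, by part (i) if $\eps_*=0$ and by the previous paragraph if $\eps_*>0$. This is a contradiction, and Theorem~\ref{th:2} is proved. \hfill$\Box$

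\section{Conclusions and further developments}

For plane flows of small variation, splitting with an admissible collision step is stable and convergent uniformly in the Knudsen number, whatever pattern of shocks develops. The argument has some limits. It is perturbative, and jumps in the data have to be smoothed at the scale $\max(\eps,\Delta t)$. It gives no rate of convergence, because the limit is identified by compactness.

The exponential locality in (H1) comes from the growth of the collision frequency with $|v|$. This is the reason for the tail relaxation in (\ref{eq:scheme}). For the same reason, the unmodified schemes of \cite{DP} for Maxwell molecules are covered only at $\eps=0$. Finally, by \cite{BBJ1,BBJ2} one should not expect uniform BV bounds on a fixed spatial grid, so fully discrete versions of Theorem~\ref{th:2} are likely to need a weaker norm.

\begin{thebibliography}{99}
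\bibitem{BBJ1} P. Baiti, A. Bressan, H. K. Jenssen, {\em An instability of the Godunov scheme}, Comm. Pure Appl. Math. 59 (2006).
\bibitem{BBJ2} P. Baiti, A. Bressan, H. K. Jenssen, {\em BV instability for the Lax-Friedrichs scheme}, arXiv:math/0502043.
\bibitem{BM} C. Baranger, C. Mouhot, {\em Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials}, Rev. Mat. Iberoamericana 21 (2005).
\bibitem{Bi} S. Bianchini, {\em BV solutions of the semidiscrete upwind scheme}, Arch. Ration. Mech. Anal. 167 (2003).
\bibitem{BB} S. Bianchini, A. Bressan, {\em Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. 161 (2005).
\bibitem{Br} Y. Brenier, {\em Averaged multivalued solutions for scalar conservation laws}, SIAM J. Numer. Anal. 21 (1984).
\bibitem{BG} A. Bressan, G. Guerra, {\em Unique solutions to hyperbolic conservation laws with a strictly convex entropy}, J. Differential Equations 387 (2024); arXiv:2305.10737.
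\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, {\em The Mathematical Theory of Dilute Gases}, Springer, 1994.
\bibitem{CKK} M. Choe, M.-J. Kang, C. Kim, {\em Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks}, arXiv:2605.24392.
\bibitem{DP} G. Dimarco, L. Pareschi, {\em Exponential Runge-Kutta methods for stiff kinetic equations}, SIAM J. Numer. Anal. 49 (2011); arXiv:1010.1472.
\bibitem{FJ} F. Filbet, S. Jin, {\em A class of asymptotic-preserving schemes for kinetic equations and related problems with stiff sources}, J. Comput. Phys. 229 (2010).
\bibitem{FR} F. Filbet, A. Rambaud, {\em Analysis of an asymptotic preserving scheme for relaxation systems}, ESAIM Math. Model. Numer. Anal. 47 (2013).
\bibitem{GPT} E. Gabetta, L. Pareschi, G. Toscani, {\em Relaxation schemes for nonlinear kinetic equations}, SIAM J. Numer. Anal. 34 (1997).
\bibitem{GD} {\em Gas dynamics from the Boltzmann equation}, preprint, arXiv:2612.37304 (2026).
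\bibitem{Gl} J. Glimm, {\em Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).
\bibitem{Gr} H. Grad, {\em Asymptotic theory of the Boltzmann equation II}, in Rarefied Gas Dynamics, Vol. I, Academic Press, 1963.
\bibitem{HS} J. Hu, R. Shu, {\em On the uniform accuracy of implicit-explicit backward differentiation formulas (IMEX-BDF) for stiff hyperbolic relaxation systems and kinetic equations}, Math. Comp. 90 (2021).
\bibitem{Jin} S. Jin, {\em Efficient asymptotic-preserving (AP) schemes for some multiscale kinetic equations}, SIAM J. Sci. Comput. 21 (1999).
\bibitem{Pe} B. Perthame, {\em Boltzmann type schemes for gas dynamics and the entropy property}, SIAM J. Numer. Anal. 27 (1990).
\bibitem{Pu} D. I. Pullin, {\em Direct simulation methods for compressible inviscid ideal-gas flow}, J. Comput. Phys. 34 (1980).
\bibitem{SK} Y. Shizuta, S. Kawashima, {\em Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J. 14 (1985).
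\bibitem{St} H. Struchtrup, {\em The BGK-model with velocity-dependent collision frequency}, Contin. Mech. Thermodyn. 9 (1997).
\bibitem{Va} A. Vasseur, {\em Convergence of a semi-discrete kinetic scheme for the system of isentropic gas dynamics with $\gamma=3$}, Indiana Univ. Math. J. 48 (1999).
\bibitem{Vi} C. Villani, {\em Fisher information estimates for Boltzmann's collision operator}, J. Math. Pures Appl. 77 (1998).
\end{thebibliography}
\end{document}
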